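# Almost all arcs lie on conics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic number and the typical structure of arcs over fields of odd order. For odd $q$, the plane $PG(2,q)$ has $(q^5-q^2+o(1))2^{q+1}$ arcs, and almost all of them lie on conics. For prime $q$, almost all arcs of size $m$ lie on conics once $m\ge C\sqrt q(\log q)^{3/2}$, a range that is optimal up to the logarithmic factor. We prove the corresponding statements in every fixed dimension: almost all long MDS codes are Reed–Solomon codes. The main tool is a robust form of Segre's theorem over prime fields, which tolerates $\varepsilon q^2$ collinear triples. We also show that, for all odd $q$, a set without tangents has at least $(1+c)q$ points.

## 1. Introduction

An *arc* in $PG(k-1,q)$ is a set of points, any $k$ or fewer of which are linearly independent. The standard examples are the subsets of a *normal rational curve*, which is a projective image of $\{(s_1^{k-1}:s_1^{k-2}s_2:\dots:s_2^{k-1})\}$. For $k=3$ this is a conic; conics are always nonsingular here.

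A normal rational curve has $q+1$ points and is determined by any $k+2$ of them. For large $q$ the number of these curves is
$$\nu_k(q)=|PGL_k(q)|/|PGL_2(q)|,\qquad \text{so that }\ \nu_3(q)=q^5-q^2 .$$

### Previous results

*Counting.* Following Roche-Newton and Warren [15], Bhowmick and Roche-Newton [3] showed that $\mathbb F_q^2$ has $2^{(1+o(1))q}$ arcs. Nenadov [13] showed that at most $\binom{(1+\varepsilon)q}{m}$ of them have size $m$, provided $m\ge C_\varepsilon\sqrt q(\log q)^{3/2}$. In $\mathbb F_q^{k-1}$, Chen, Liu, Nie and Zeng [6] bounded the total by $2^{q+q^{1-1/(2k-1)+o(1)}}$, and the number of size $m\ge q^{1-1/k}(\log q)^3$ by $\binom{(1+o(1))q}{m}$.

These bounds leave a superpolynomial factor undetermined, and they do not describe a typical arc. Asymptotic formulas were known for fixed $m$ [11].

*Structure.* Segre [16] proved that a planar arc of size $q+1$ is a conic when $q$ is odd. For prime $q$, Voloch [19] proved that a planar arc with more than $44q/45+2$ points lies on a conic. See [2] for a survey. Segre's method has also been applied to sets with very few collinear triples [1, 5].

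### New results

**Theorem 1.** *Fix $k\ge3$. There are $C,c>0$ such that the following holds for all sufficiently large odd $q$ and all $m\le q+1$. Let $X$ be the number of arcs of size $m$ in $PG(k-1,q)$ that lie on no normal rational curve.*

*(a) If $q$ is prime and $m\ge C\sqrt q(\log q)^{3/2}$, then $X\le e^{-cm^2/q}\binom{q+1}{m}$.*

*(b) If $m\ge q^{1-1/(3k)}$, then $X\le e^{-cm/\sqrt q}\binom{q+1}{m}$.*

*In both cases the number of arcs of size $m$ is $(\nu_k(q)+o(1))\binom{q+1}{m}$. As $q\to\infty$ through odd prime powers, the total number of arcs is $(\nu_k(q)+o(1))2^{q+1}$.*

In the affine setting of [13], we sort conics by their intersection with the line at infinity. In these ranges the number of arcs of size $m$ in $\mathbb F_q^2$ is then
$$\frac{q^3(q-1)^2}{2}\binom{q+1}{m}+q^2(q^2-1)\binom qm+\frac{q^3(q^2-1)}2\binom{q-1}{m}+o\!\left(\binom{q+1}{m}\right).$$

The columns of a generator matrix of an $[m,k]_q$ MDS code form an arc. Arcs on normal rational curves correspond to (possibly extended) generalized Reed–Solomon codes. Thus, in the same ranges, almost all MDS codes are Reed–Solomon codes.

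For $k=3$ the range in (a) is optimal up to the logarithmic factor. Indeed, for $6\le m\le\sqrt q$, greedy selection gives at least $(q^2/2)^m/m!$ arcs, and almost none of these lie on conics. We do not determine the correct power of the logarithm, and we do not claim that the other ranges are optimal. For even $q$ and $k=3$ the theorem is false, because a conic can be extended by its nucleus.

Part (a) rests on the following stability theorem. Call a pair of points of $S\subseteq PG(2,q)$ *bad* if its line contains a third point of $S$. Let $b(S)$ be the number of bad pairs. It is at most three times the number of collinear triples.

**Theorem 2 (robust Segre theorem).** *Let $\varepsilon_0=10^{-12}$ and let $q$ be a sufficiently large prime. If $|S|\ge(1-\varepsilon_0)q$ and $b(S)\le\varepsilon_0q^2$, then all but at most $2b(S)/q$ points of $S$ lie on a conic.*

A smooth cubic shows that the hypothesis on $b(S)$ is optimal up to the constant. The theorem fails for square $q$, where there are complete arcs of size $q-\sqrt q+1$ (see [2]).

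Theorem 2 also gives stability for the Kakeya theorem of Blokhuis and Mazzocca [4]. Take one line in each direction of $\mathbb F_q^2$. Their union has $\binom{q+1}2+\sigma$ points, where $\sigma=\sum_P\binom{m_P-1}{2}$ and $m_P\geq 1$ counts the lines through a point $P$ of the union. The dual point set has at most $3\sigma$ bad pairs. So if $q$ is a large prime and $\sigma\le\varepsilon_0q^2/3$, all but $6\sigma/q$ of the lines are tangent to one conic.

Our last result holds for every odd $q$. The best previous bound we know of is $q+\frac14\sqrt{2q}+2$, due to Blokhuis, Seress and Wilbrink [5].

**Theorem 3.** *Let $q$ be odd. If a nonempty set $S\subseteq PG(2,q)$ meets no line in exactly one point, then $|S|>(1+\frac1{600})q$.*

### Method

Section 2 constructs an analogue of Segre's envelope of tangents [17] for sets in which a small constant proportion of the pairs is bad. The rational-function form of Segre's lemma of tangents goes back to [1, 5]. We glue these functions together by interpolation, in the spirit of Berlekamp–Welch decoding, and then isolate one component of the resulting curve by a parity argument.

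Section 3 studies that component using the linear series of conics, as Voloch [19] and Hirschfeld and Korchmáros [8] did for arcs. For non-prime $q$ we do not classify the possible curves, but we show that there are few of them. Sections 4–6 combine this with an extension of Nenadov's container argument.

Throughout, $q$ is a power of an odd prime $p$, $\mathbb K=\overline{\mathbb F}_q$, and "rational" means defined over $\mathbb F_q$. From Section 3 on, $q$ is sufficiently large. Implied constants may depend on $k$.

## 2. An envelope for sets that are nearly arcs

The *defect* of a nonempty set $S\subseteq PG(2,q)$ is
$$\max_{x\in S}\ \sum_{\text{lines }\ell\ni x}\bigl||\ell\cap S|-2\bigr|.$$
For an arc it equals $q+2-|S|$.

Represent each point $x$ by a fixed vector of $\mathbb F_q^3$, and let $L_x$ be the line $x\cdot u=0$ in the dual plane over $\mathbb K$. We write $I_P$ for intersection multiplicity at $P$.

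**Theorem 4.** *Let $t$ be a positive integer with $600t<q$, and let $S$ have defect at most $t$. Then the dual plane contains an absolutely irreducible curve $\Gamma$ over $\mathbb F_q$, of degree $2\le d\le14t$, with at least $(q-600t)d/2$ contact points. Here a contact point is a smooth rational point $P$ of $\Gamma$ that lies on $L_x$ for exactly one $x\in S$ and satisfies $I_P(\Gamma,L_x)=2$.*

*Proof.* Let $m_P$ be the number of lines $L_x$, $x\in S$, through $P$. If $m_P\ge2$, then $P$ is rational. Call $P$ a *node* if $m_P=2$.

For each $x\in S$,
$$\tau:=q+2-|S|=\sum_{P\in L_x(\mathbb F_q)}(2-m_P),$$
so $|\tau|\le t$. Since $m_P-1\le2(m_P-2)$ when $m_P\ge3$, all but at most $2t$ of the other lines meet $L_x$ in nodes.

**Step 1: the lemma of tangents.** Let $u^{(q)}$ be the coordinatewise $q$-th power of $u$. If $x\cdot u=0$, then $u\times u^{(q)}=\lambda_x(u)\,x$. Here $\lambda_x$ is a form of degree $q+1$ on $L_x$, with a simple zero at each rational point. Put
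$$R_x(u)=\frac{\lambda_x(u)}{\prod_{y\in S\setminus\{x\}}y\cdot u}.$$
This is homogeneous of degree $\tau$. It has order $2-m_P$ at each rational $P\in L_x$, and no other zeros or poles. In lowest terms, $R_x=f_x/g_x$ with $\deg f_x+\deg g_x\le t$.

We claim that if $v=x\times y$ represents a node, then
$$R_x(v)=-R_y(v)\ne0. \tag{1}$$
Choose $w\in\mathbb F_q^3$ with $x\cdot w=0$ and $y\cdot w=1$, so that $v\times w=-x$. For $u=v+\beta w$ we have $\lambda_x(u)=\beta-\beta^q$ and $y\cdot u=\beta$. Hence $\lambda_x(u)/(y\cdot u)$ equals $1$ at $v$. By symmetry, $\lambda_y(u)/(x\cdot u)$ equals $1$ at $y\times x=-v$. It has odd degree $q$, so it equals $-1$ at $v$. The remaining factors of $R_x$ and $R_y$ agree, which proves (1).

**Step 2: interpolation.** We seek ternary forms $G,H$ of degrees $7t+\tau$ and $7t-\tau$ such that
$$g_x^2G-f_x^2H=0\quad\text{on }L_x,\qquad\text{for all }x\in S. \tag{2}$$
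The left side is a binary form of degree at most $8t$. By (1), if (2) holds on $L_y$ and $L_x\cap L_y$ is a node, then the form on $L_x$ already vanishes at that node.

Impose (2) one line at a time. Each of the first $2t$ lines costs at most $8t+1$ linear conditions. For $i\ge0$, line number $2t+1+i$ has at least $i$ nodes on earlier lines, so it costs at most $\max(0,8t+1-i)$ conditions. The total is at most
$$2t(8t+1)+\binom{8t+2}{2}=(8t+1)(6t+1).$$
By convexity, the pairs $(G,H)$ form a space of dimension at least $(7t+1)(7t+2)$, which is larger. So (2) has a nonzero solution. Both $G$ and $H$ are nonzero, since otherwise the other would vanish on $|S|>8t$ lines.

Call $L_x$ *exceptional* if $H$ vanishes identically on it, and *good* otherwise. There are at most $8t$ exceptional lines and at least $q-9t$ good lines. On a good line $L_x$ we have $G/H=R_x^2$.

Up to a constant, write $G/H=\prod_i\Gamma_i^{e_i}$, where the $\Gamma_i$ are distinct irreducible curves over $\mathbb K$, identified with their equations, and $e_i\ne0$. Then $\sum_i|e_i|\deg\Gamma_i\le14t$, and no $\Gamma_i$ is a good line. For every point $P$ of a good line $L$,
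$$\sum_ie_iI_P(\Gamma_i,L)=\begin{cases}2(2-m_P)&\text{if $P$ is rational},\\0&\text{otherwise.}\end{cases} \tag{3}$$

**Step 3: some $e_i$ is odd.** Suppose instead that $G/H=\Psi^2$. On each good line $L_x$ we then have $\Psi=\sigma_xR_x$ with $\sigma_x=\pm1$.

A good line meets all but at most $16t$ of the other lines in nodes that lie on no $\Gamma_i$. So there are three good lines that meet pairwise in such nodes. By (1), their three signs are pairwise opposite, which is impossible.

**Step 4: a component with odd exponent.** Among the $\Gamma_i$ with $e_i$ odd, let $\Gamma=\Gamma_1$ have the least $|e_i|$. Put
$$e=e_1,\qquad d=\deg\Gamma,\qquad W=\prod_{i\ne1}\Gamma_i^{|e_i|}.$$
For a point $P\in\Gamma$ of multiplicity $\mu$, define
$$w_P=|e|\mu(\mu-1)+I_P(\Gamma,W)+\sum_{L\text{ exceptional},\ L\ne\Gamma}I_P(\Gamma,L).$$
Bézout's theorem and the genus inequality $\sum_P\mu(\mu-1)\le d^2$ give
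$$\sum_Pw_P\le14td+8td=22td. \tag{4}$$

Suppose that $w_P=0$ and that $P$ lies on a good line $L$. The left side of (3) is then $eI_P(\Gamma,L)\neq0$, so $P$ is rational and $I_P(\Gamma,L)$ is even. Hence $d\ge2$, and $L$ is the tangent at the smooth point $P$. This applies to every good line through $P$, and no exceptional line passes through $P$. So $m_P=1$, and (3) gives $I_P(\Gamma,L)=2$. Thus $P$ is a contact point.

For the other points we claim that
$$w_P>0\quad\Longrightarrow\quad\sum_{L\text{ good}}I_P(\Gamma,L)\le23w_P. \tag{5}$$

*Bounding the number of lines through $P$.* Let $r$ be the number of good lines through $P$, and put $\mu^*=\sum_i|e_i|\operatorname{mult}_P\Gamma_i\ge1$. If $r>\mu^*$, then $P$ is rational and some good line through $P$ lies in none of the tangent cones of the $\Gamma_i$. By (3), $r\le m_P\le2+\mu^*/2$. In all cases, therefore, $r\le3\mu^*$.

If $\mu\ge2$, then $\mu\mu^*\le2w_P$. The same holds if $\mu=1$ and another component with odd exponent passes through $P$, by the minimality of $|e|$. In the remaining case, parity in (3) forces every good line through $P$ to be the tangent to $\Gamma$, so $\mu r\le1$. Hence $\mu r\le6w_P$ always.

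The definition of $w_P$ also gives $\mu(m_P-r)\le w_P+1$, where the $1$ allows for $\Gamma$ being an exceptional line. Hence $\mu m_P\le8w_P$.

*Bounding the tangencies.* Let $\gamma$ be a branch of $\Gamma$ at $P$, of multiplicity $\mu_\gamma$, and let $L$ be a good line through $P$. By (3),
$$\operatorname{ord}_\gamma L\le I_P(\Gamma,L)\le2m_P+I_P(W,L).$$
Take affine coordinates centred at $P$ with $L=\{Y=0\}$. Writing $W=W(X,0)+YW_1$ shows that
$$\operatorname{ord}_\gamma W\ge\min\bigl(\operatorname{ord}_\gamma L,\ I_P(W,L)\bigr).$$
Whichever term is the minimum, we obtain $\operatorname{ord}_\gamma L\le2m_P+\operatorname{ord}_\gamma W$.

All but one of the lines through $P$ have order $\mu_\gamma$ on $\gamma$. So the orders of the good lines on $\gamma$ sum to at most $r\mu_\gamma+2m_P+\operatorname{ord}_\gamma W$. Summing over the at most $\mu$ branches gives
$$\sum_{L\text{ good}}I_P(\Gamma,L)\le\mu r+2\mu m_P+I_P(\Gamma,W)\le23w_P,$$
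which is (5).

Let $N$ be the number of contact points. By Bézout's theorem, (4) and (5),
$$2N\ge(q-9t)d-506td=(q-515t)d .$$
In particular $N>d^2$. So $d\ge2$, and $\Gamma$ coincides with its Frobenius conjugate by Bézout's theorem. Thus $\Gamma$ is defined over $\mathbb F_q$. ∎

*Proof of Theorem 3.* A set without tangents has defect exactly $|S|-q-2\ge0$. Put $t=|S|-q-1$. If $600t<q$, Theorem 4 gives a contact point, which corresponds to a line meeting $S$ exactly once. Hence $t\ge q/600$. ∎

## 3. Curves with many rational points

Consider an absolutely irreducible curve over $\mathbb F_q$ of genus $g$, whose smooth model has $N$ rational points. Let $F$ be its function field over $\mathbb K$. A base-point-free linear series of dimension $r$ and degree $\Delta$, spanned by $h_0,\dots,h_r\in F$, has *orders* $0=\omega_0<\dots<\omega_r\le\Delta$. These are the vanishing orders of its members at a general point. We use four known facts.

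* **(F1)** At every point, the $i$-th vanishing order is at least $\omega_i$. If $\omega$ is an order and $p\nmid\binom\omega j$, then $j$ is an order [18, §1].
* **(F2)** If the series is defined over $\mathbb F_q$, then $rN\le2g(\omega_1+\dots+\omega_r)+(q+r)\Delta$. This is a weak form of the Stöhr–Voloch bound [18, Proposition 2.1 and Theorem 2.13].
* **(F3)** If $Q$ is a power of $p$ and $\omega_r\ge Q$, then $h_0,\dots,h_r$ are linearly dependent over $F^Q$ [7].
* **(F4)** If $r\ge2$ and the series maps the curve birationally onto its image, then $g\le\Delta^2/(2r-2)$. This is a weak form of Castelnuovo's bound, which holds in every characteristic [14]; see also [9, Chapter 7].

Call an absolutely irreducible plane curve over $\mathbb F_q$ *rich* if its degree satisfies $3\le d\le q/1000$ and it has at least $0.49qd$ smooth rational points that are not inflections.

**Proposition 5.** *If a rich curve of degree $d$ exists, then $q$ is not prime and $d\ge0.14\sqrt q$. Such a curve has at most $0.51qd$ smooth rational points. The number of rich curves of degree $d$ is at most $q^{O(d^4/q^2)}$.*

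*Proof.* Let $\Gamma$ be rich, so $g\le d^2/2$. By (F1), the series cut by lines has orders $0,1,2$. Then (F2) gives $2N\le3d^2+(q+2)d$, so $N\le0.51qd$.

Weil's bound gives $0.49qd\le q+1+2g\sqrt q$, so $g\ge0.07d\sqrt q$. In particular, $d\ge0.14\sqrt q$ and $g\ge d$.

At a smooth point that is not an inflection, products of two lines vanish to orders $0,1,2,3,4$. By (F1), the series cut by conics has orders $0,1,2,3,4,Q$ for some $5\le Q\le2d$. Now (F2) gives $2.45qd\le6gQ+2(q+5)d$, and hence
$$gQ\ge qd/15. \tag{6}$$
Thus $Q\ge2q/(15d)>8$.

If $Q$ were not a power of $p$, there would be $0<j<Q$ with $p\nmid\binom Qj$. By (F1), both $j$ and $Q-j$ would be at most $4$, which is impossible. So $Q$ is a power of $p$. Since $Q\le2d<q$, the number $q$ is not prime.

To count rich curves, we show that $\Gamma$ satisfies an equation with few monomials. Let $X,Y$ be affine coordinates, let $D_\infty$ be the divisor cut by the line at infinity, and put
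$$(h_0,\dots,h_5)=(1,X,Y,X^2,XY,Y^2).$$
By (F3) there is a nontrivial relation
$$\sum_iz_i^Qh_i=0,\qquad z_i\in F. \tag{7}$$
Normalize the last nonzero coefficient to be $1$, and call its monomial $h_*$. Let $E$ be the least effective divisor such that all $z_i$ lie in the Riemann–Roch space $\mathcal L(E)$.

Let $\xi$ be a separating variable. The Hasse derivatives $D_\xi^{(j)}$ with $j\le4$ are $F^Q$-linear. Applying them to (7) shows that $(z_i^Q)_i$ is proportional to the vector of signed maximal minors of the matrix $(D_\xi^{(j)}h_i)_{j\le4,\,i\le5}$, which has rank $5$. These minors are Wronskians, and they lie in $\mathcal L(10\operatorname{div}(d\xi)+10D_\infty)$. Therefore
$$Q\deg E\le10(2g-2)+10d\le30g.$$

Set
$$a=\lceil36d^2/g\rceil,\qquad b=\lceil90ag/(Qd)\rceil,\qquad D=3aE+bD_\infty .$$
By (6), $a\le37d^2/g\le555dQ/q<Q$. Since $Q\le2d$, we have $b=O(d/Q)$. Hence $ab=O(d^2/q)$. Also $\deg D\le2bd$ and $1,X,Y\in\mathcal L(D)$, so (F4) gives
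$$\dim\mathcal L(D)\le 2b^2d^2/g+2\le3b^2d^2/g .$$

Give $X$ weight $2$ and $Y$ weight $3$. Relation (7) expresses $h_*$ in terms of monomials of smaller weight and no larger degree. Take any monomial of degree at most $a$ and apply this substitution repeatedly. After at most $3a$ rounds, only monomials of degree at most $a$ that are not divisible by $h_*$ remain. There are at most $2a+1$ of these, and their coefficients are $Q$-th powers of elements of $\mathcal L(3aE)$.

It follows that the functions
$$X^{i+Qi'}Y^{j+Qj'},\qquad i+j\le a,\quad i'+j'\le b, \tag{8}$$
span a $\mathbb K$-space of dimension at most
$$(2a+1)\dim\mathcal L(D)\le\frac{9ab^2d^2}{g}\le\frac{a^2b^2}{4}<\binom{a+2}2\binom{b+2}2 .$$
They are therefore linearly dependent on $\Gamma$ over $\mathbb K$, and hence over $\mathbb F_q$. They are distinct monomials, because $a<Q$. So $\Gamma$ is a component of a curve defined by a nonzero $\mathbb F_q$-combination of the monomials (8).

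There are $q^{O(1)}$ choices for $(Q,a,b)$, then $q^{O(d^4/q^2)}$ choices for the coefficients, and then $q^{O(1)}$ choices for the component. Since $d\ge0.14\sqrt q$, the stated bound follows. ∎

**Corollary 6.** *Let $S$ have defect at most $t$, where $1\le t\le q/10^5$. Then either some conic contains at least $0.99q$ points of $S$, or the curve given by Theorem 4 is rich.*

*Proof.* The curve has degree $d\le q/1000$ and at least $0.497qd$ contact points. If $d\ge3$, it is rich. If $d=2$, at least $0.99q$ of the lines $L_x$ are tangent to it, and the corresponding points $x$ lie on the dual conic. ∎

*Proof of Theorem 2.* Put $\delta=10^{-6}$. Delete from $S$ the points that lie in more than $\delta q$ bad pairs. The remaining set $S'$ has at least $(1-3\delta)q$ points.

For $x\in S'$, the sum $s=\sum_{\ell\ni x}\max(0,|\ell\cap S'|-2)$ is at most $\delta q$. The number of tangents to $S'$ at $x$ is $q+2-|S'|+s$. So $S'$ has defect at most $5\delta q+2$. Since $q$ is prime, Proposition 5 and Corollary 6 give a conic $K$ with $|S\cap K|\ge0.99q$.

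A point $z\in S\setminus K$ lies on at least $(q-1)/2$ secants of $K$. At least $q/4$ of these have both their points of $K$ in $S$. So $z$ forms a bad pair with at least $q/2$ points of $K$. Hence $|S\setminus K|\le2b(S)/q$. ∎

## 4. Containers

From now on $n=q+1$ and $\mathbb P=PG(k-1,q)$. A set $B$ of $k-2$ points is *$R$-thin for $U\subseteq\mathbb P$* if $U$ can be covered by at most $R$ hyperplanes that contain $B$. Every such $B$ is $n$-thin for $\mathbb P$.

The next lemma extends the argument of [13], and uses the algorithm of Kleitman and Winston [12].

**Lemma 7.** *Fix $\beta>0$. Let $q^{-1/3+1/(6k)}\le\eta\le1$, let $n/2\le R\le n$, and let $U\subseteq\mathbb P$. There is a family of*
$$\exp\bigl(O_\beta(\sqrt{q/\eta}\,(\log q)^{3/2})\bigr)$$
*sets, each of size at most $(1+2\eta)R$, with the following property. If $A\subseteq U$ is an arc and at least a $\beta$-fraction of its $(k-2)$-subsets are $R$-thin for $U$, then $A$ lies in a member of the family.*

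*Proof.* Let $f=\lceil C_1\sqrt{q\log q/\eta}\,\rceil$, where $C_1$ is large in terms of $k$ and $\beta$. Then $2f\le\eta R$. Put all sets of size at most $f$ into the family.

Suppose $|A|>f$. By averaging, some $f$-set $F\subseteq A$ has at least $\beta\binom f{k-2}$ thin subsets. Define a graph on $U\setminus F$ by joining $x$ and $y$ if $B\cup\{x,y\}$ is dependent for some $(k-2)$-set $B\subseteq F$. Then $A\setminus F$ is independent in this graph.

Each edge $xy$ arises from at most $k^2f^{k-3}$ sets $B$. Indeed, when $B$ is listed in order, some element lies in the span of $x$, $y$ and the earlier elements. That span is a proper subspace, so it contains at most $k-1$ points of $F$.

Let $V\subseteq U\setminus F$ have size at least $(1+\eta)R$. A thin set $B$ splits $V$ into at most $R$ cliques. It therefore gives at least
$$\frac{|V|^2}{2R}-\frac{|V|}2\ge\frac{\eta|V|^2}{4n}$$
edges in $V$. So the graph induced on $V$ has a vertex of degree at least $\gamma|V|$, where $\gamma=\Omega(\beta\eta f/q)$.

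Start with $V=U\setminus F$. While $|V|\ge(1+\eta)R$, take a vertex of maximum degree in $V$, breaking ties by a fixed order. If it is not in $A$, delete it. If it is in $A$, record it and delete it together with its neighbours.

Each recorded vertex multiplies $|V|$ by at most $1-\gamma$. So, for large $C_1$, the set $F'$ of recorded vertices has size at most $f$. The final set $V$ is determined by $(F,F')$, and $A\subseteq F\cup F'\cup V$. There are $q^{O(f)}$ such sets, each of size at most $(1+2\eta)R$. ∎

## 5. Large arcs

A planar arc is *complete* if it is maximal under inclusion. Write $t(K)=q+2-|K|$, which is at least $1$ because $q$ is odd. Call a complete arc *large* if $t(K)\le q/10^5$. Conics are large complete arcs.

Parts (i) and (ii) below are classical, with better constants [17, 19]. We include their short proofs.

**Lemma 8.** *Let $K$ be a large complete arc.*

*(i) Every point outside $K$ lies on at least $0.49q$ secants of $K$.*

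*(ii) If $K$ is not a conic, then $q$ is not prime and $t(K)\ge\sqrt q/100$.*

*(iii) The number of large complete arcs other than conics with $t(K)\le t$ is at most $\exp\bigl(O(tq^{-1/8}(\log q)^{3/2})\bigr)$.*

*Proof.* (i) Put $t=t(K)$. In the notation of Section 2, each $R_x$ is now a form of degree $t$, and any two of the lines meet in a node. Repeat Step 2 with $\deg G=2t$ and $H$ constant. There are at most $\binom{2t+2}2$ conditions on $\binom{2t+2}2+1$ unknowns, so we obtain $G$ with $G=R_x^2$ on every $L_x$.

Thus $G$ vanishes at every tangent of $K$ and at no secant. A point $z\notin K$ lies on a secant, by completeness, so $G$ does not vanish identically on $L_z$. Hence $z$ lies on at most $2t$ tangents, and on at least $(|K|-2t)/2\ge0.49q$ secants.

It follows that distinct large complete arcs $K,K'$ satisfy
$$|K\setminus K'|\ge0.49q, \tag{9}$$
because $K'$ omits a point of $K$ from each secant through a point of $K'\setminus K$.

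(ii) By (9) and Corollary 6, the curve that Theorem 4 assigns to $K$ is rich. Its degree is at most $14t(K)$. Now apply Proposition 5.

(iii) Suppose that $K$ and $K'$ are assigned the same rich curve, of degree $d$. Each has at least $0.49qd$ contact points, among at most $0.51qd$ smooth rational points. So they share at least $0.47qd$ contact points. The tangent at a shared contact point is $L_x$ for some $x\in K\cap K'$, and each $x$ arises at most $d/2$ times. Hence $|K\cap K'|\ge0.94q$, and $K=K'$ by (9). By Proposition 5, the logarithm of the number of arcs in question is $O((t^4/q^2)\log q)$.

For a second bound, apply Lemma 7 to the whole plane with $R=n$ and $\eta=1/10$. By (9), each container holds at most one large complete arc. So the logarithm is also $O(\sqrt q(\log q)^{3/2})$. Finally,
$$\min(t^4/q^2,\sqrt q)\le(t^4/q^2)^{1/4}(\sqrt q)^{3/4}=tq^{-1/8}.\qquad∎$$

We pass to higher dimensions by projection. Let $B=\{b_1,\dots,b_{k-2}\}\subseteq\mathbb P$ be independent, and put $B_i=B\setminus\{b_i\}$. Let $\pi_i$ be the projection from $\langle B_i\rangle$ onto the quotient plane. For $k=3$ this is the identity.

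A *model* with *base* $B$ is a choice, for each $i$, of a large complete arc $K_i$ in that plane with $\pi_i(b_i)\in K_i$. Its point set is
$$M=B\cup\{x\notin\langle B\rangle:\ \pi_i(x)\in K_i\text{ for all }i\}.$$
Put $t(M)=\max_it(K_i)$. Call an arc of $\mathbb P$ *long* if it has at least $(1-\varepsilon)n$ points, where from now on $\varepsilon=10^{-6}$.

**Lemma 9.**

*(i) Each $\pi_i$ is injective on $M\setminus B$, and $|M|\le n+k-t(M)$.*

*(ii) If all the $K_i$ are conics, then either $M$ is a normal rational curve or $M\setminus B$ lies in a hyperplane.*

*(iii) If $T$ is a long arc and $B\subseteq T$, then $T$ lies in a model with base $B$. Every model containing a long arc has at most $n$ points.*

*(iv) Let $T\subseteq M$ have at least $0.99n$ points. Let $Z$ be a set of $j\ge1$ points outside $M$ such that $B\cup Z$ is an arc. Then there is a graph on $T$, with maximum degree at most $j$ and at least $jq/(5k)$ edges, such that no arc containing $B\cup Z$ contains an edge.*

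*Proof.* Choose coordinates $(x_1,\dots,x_{k-2},s_1,s_2)$ in which $b_i$ is the $i$-th basis vector. Then $\pi_i(x)=(x_i:s_1:s_2)$ and $\pi_i(b_i)=(1:0:0)$.

(i) A line through $(1:0:0)$ contains at most one further point of $K_i$. So a point of $M\setminus B$ is determined by $(s_1:s_2)$. Both claims follow.

(ii) The conic $K_i$ has an equation $x_i\ell_i(s)=g_i(s)$, with $\ell_i$ linear, $g_i$ quadratic and $\ell_i\nmid g_i$. Put $\Lambda=\prod_i\ell_i$. Then $M\setminus B$ is the image of $\{s\in PG(1,q):\Lambda(s)\ne0\}$ under
$$\phi=(g_1\Lambda/\ell_1:\dots:g_{k-2}\Lambda/\ell_{k-2}:s_1\Lambda:s_2\Lambda).$$
The coordinates of $\phi$ are $k$ binary forms of degree $k-1$. If they are linearly dependent, the image lies in a hyperplane. Otherwise $\phi$ parametrizes a normal rational curve. In that case the forms have no common factor, so the $\ell_i$ have distinct zeros, and $\phi$ sends the zero of $\ell_i$ to $b_i$. Thus $M$ is the whole curve.

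(iii) Let $K_i$ be a complete arc containing the planar arc $\pi_i(T\setminus B_i)$. This gives a model containing $T$. Now take any model containing $T$. If all its $K_i$ are conics, it is a normal rational curve by (ii). Otherwise it has fewer than $n$ points, by (i) and Lemma 8(ii).

(iv) Each $z\in Z$ lies outside $\langle B\rangle$, so $\pi_i(z)\notin K_i$ for some $i$. Fix an $i$ for which this holds for at least $j/k$ points $z$.

The set $\pi_i(T\setminus B)$ omits at most $0.02q$ points of $K_i$. By Lemma 8(i), each such $z$ gives a matching of at least $0.47q$ pairs $\{x,y\}\subseteq T\setminus B$ for which $B_i\cup\{x,y,z\}$ is dependent. The points $\pi_i(z)$ are distinct and no three are collinear, so each pair lies in at most two matchings. Take the union of the matchings. ∎

We also need Theorem 2 in higher dimensions.

**Lemma 10.** *There is $\delta=\delta(k)>0$ such that the following holds for prime $q$. Suppose $k\le|U|\le(1+\delta)n$, and at most a $\delta$-fraction of the $(k-2)$-subsets of $U$ are $(1-\delta)n$-thin for $U$. Then $U$ contains a long arc.*

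*Proof.* In this proof, "thin" means $(1-\delta)n$-thin for $U$. A dependent $(k-2)$-set is thin, because it lies in a hyperplane with any two further points.

Call a $(k-3)$-subset of $U$ *typical* if at most a $2k\delta$-fraction of its one-point extensions in $U$ are thin. By Markov's inequality, at most a $1/(2k)$-fraction of these subsets are not typical. So there is a $(k-2)$-set $B\subseteq U$ that is not thin and for which every $B_i$ is typical.

Let $S_i=\pi_i(U\setminus\langle B_i\rangle)$. If $b\in U\setminus B_i$ and $B_i\cup\{b\}$ is not thin, then more than $(1-\delta)n$ lines join $\pi_i(b)$ to other points of $S_i$. Since $|S_i|\le(1+\delta)n$, the point $\pi_i(b)$ lies in at most $4\delta n$ bad pairs. Hence $|S_i|\ge(1-\delta)n$ and $b(S_i)=O(\delta n^2)$.

For small $\delta$, Theorem 2 gives a conic $K_i$ with $|S_i\setminus K_i|=O(\delta n)$. Moreover $\pi_i(b_i)\in K_i$, because only $n/2+O(\delta n)$ lines through a point outside $K_i$ can meet the rest of $S_i$.

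These conics define a model $M$. At least $|S_i\cap K_i|$ points of $U$ map into $K_i$, and at most $2\delta n$ points of $U$ lie in $\langle B\rangle$. So $|U\setminus M|=O(\delta n)$.

If $M\setminus B$ lay in a hyperplane, most $(k-2)$-subsets of $U$ would lie in that hyperplane and would be thin. So $M$ is a normal rational curve by Lemma 9(ii). For small $\delta$, the arc $U\cap M$ is long. ∎

## 6. Proof of Theorem 1

Let $m$ be in one of the ranges of Theorem 1.

### Elementary estimates

For $r\le n$ and $0<\eta\le1/4$,
$$\binom Nr\le e^{-(n-N)r/n}\binom nr\quad\text{if }N\le n, \tag{10}$$
$$\binom Nr\le e^{O(\eta\log(1/\eta))r}\binom nr\quad\text{if }N\le(1+2\eta)n. \tag{11}$$
For (10), the ratio of the binomial coefficients is at most $(N/n)^r$. For (11), write $N=n+u$ with $u\geq0$. The ratio is then $\prod_{i=1}^u\frac{n+i}{n+i-r}$. This is at most $e^{2ur/n}$ if $r\le n/2$, and at most $\binom{n+u}u$ otherwise.

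Next let $Y$ be a uniformly random $r$-subset of an $N$-set, where $n/2\le N\le2n$.

* **(P1)** Given $\nu$ disjoint $k$-sets, $Y$ contains none of them with probability at most $2\exp(-\nu(r/4n)^k)$.
* **(P2)** Given a graph with maximum degree at most $j$ and at least $jq/(5k)$ edges, $Y$ is independent with probability at most $2\exp(-c_1\min(jr^2/q,\,r))$, where $c_1=c_1(k)>0$.

To see this, keep each point independently with probability $\rho=r/(2N)$. The resulting set has at most $r$ points with probability at least $1/2$. Both events are decreasing, so passing to this random set costs at most a factor $2$. Now (P1) is immediate. For (P2), let $\mu\ge jq\rho^2/(5k)$ be the expected number of edges. Janson's inequality [10, Theorem 2.14] bounds the probability by $\exp(-\mu/(2+4j\rho))$.

### Containers that contain a long arc

**Proposition 11.** *There is $\eta_0=\eta_0(k)>0$ with the following property. Let $\mathcal U$ be a family of at most $e^{\eta_0m}$ sets, each of size at most $(1+2\eta_0)n$ and each containing a long arc. Then the number of arcs of size $m$ that lie in a member of $\mathcal U$ but on no normal rational curve satisfies the relevant bound of Theorem 1.*

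*Proof.* For each $U\in\mathcal U$, fix a long arc $T\subseteq U$. For each $(k-2)$-set $B\subseteq T$, fix a model $M\supseteq T$ with base $B$. Put $j_0=\lceil q/m\rceil$. We divide the arcs $A\subseteq U$ into three classes.

*Class 1: $|A\cap T|<m/2$.* For small $\eta_0$ we have $|U\setminus T|\le|U|/100$. So there are at most $2^m100^{-m/2}\binom{|U|}m=5^{-m}\binom{|U|}m$ such arcs.

For every other $A$, choose $B\subseteq A\cap T$ and let $M$ be the corresponding model.

*Class 2: $|A\setminus M|\ge j_0$.* Choose $Z\subseteq A\setminus M$ of size $j_0$. There are $q^{O(j_0)}=e^{o(m)}$ choices for $(B,Z)$. For each, Lemma 9(iv) and (P2) leave at most $2e^{-c_1m}\binom{|U|}m$ arcs.

Sum over $U$ and use (11). If $\eta_0$ is small enough, Classes 1 and 2 contain at most $e^{-\Omega(m)}\binom nm$ arcs in all.

*Class 3: $j=|A\setminus M|<j_0$.* Here we count by models and ignore $U$. Fix a model $M$ that contains a long arc, so that $0.99n\le|M|\le n$.

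For $j\ge1$, choose $Z=A\setminus M$ and apply Lemma 9(iv) and (P2) on $M$. Since $j<q/m$ and $m-j\ge m/2$, the number of arcs is at most
$$q^{kj}\cdot2e^{-c_1jm^2/(4q)}\binom{|M|}{m-j}\ \le\ 2\Bigl(nq^ke^{-c_1m^2/(4q)}\Bigr)^j\,e^{-(n-|M|)m/(2n)}\binom nm .$$
Here we used (10) and $\binom n{m-j}\le n^j\binom nm$. As $m^2/q\ge(\log q)^3$, the sum over $j\ge1$ is at most
$$e^{-\Omega(m^2/q)}\,e^{-(n-|M|)m/(2n)}\binom nm. \tag{12}$$

There are $q^{O(1)}$ models in which every $K_i$ is a conic. Those that contain a long arc are normal rational curves, so only $j\ge1$ is relevant for them. By (12), they contribute $e^{-\Omega(m^2/q)}\binom nm$. If $q$ is prime, there are no other models, and we are done.

If $q$ is not prime, then $m\ge q^{8/9}$. Every other model has $t=t(M)\ge\sqrt q/100$. By Lemma 8(iii), the number of models with a given $t$ is at most
$$\exp\bigl(O(tq^{-1/8}(\log q)^{3/2})\bigr)=\exp(o(tm/n)).$$
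By Lemma 9(i), (10) and (12), each contributes at most $2e^{-(t-k)m/(2n)}\binom nm$ arcs, including those with $j=0$. The sum over $t\ge\sqrt q/100$ is $e^{-\Omega(m/\sqrt q)}\binom nm$. ∎

### Proof of (a)

Take $\delta$ from Lemma 10. Choose a constant $\eta$ that is small in terms of $k$, $\delta$ and $\eta_0$, and then choose $C$ large.

Lemma 7, applied to $\mathbb P$ with $R=n$, gives a family $\mathcal U$ of sets of size at most $(1+2\eta)n$ that covers all arcs. For large $C$ we have $|\mathcal U|\le e^{\eta m}$. Proposition 11 deals with the members that contain a long arc.

Let $U$ be any other member with $|U|\ge m$. By Lemma 10, more than a $\delta$-fraction of its $(k-2)$-subsets are $(1-\delta)n$-thin for $U$.

For a random $m$-subset of $U$, the fraction of its $(k-2)$-subsets that are thin has mean greater than $\delta$. Exchanging one point changes this fraction by at most $k/m$. By the Azuma–Hoeffding inequality, it is below $\delta/2$ for at most $e^{-\Omega(\delta^2m)}\binom{|U|}m$ subsets.

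To the remaining arcs in $U$, apply Lemma 7 with $R=(1-\delta)n$, with $\beta=\delta/2$, and with $\delta/4$ in place of $\eta$. For large $C$, they lie in at most $e^{\delta m/4}$ sets of size at most $(1-\delta/2)n$. By (10), there are at most $e^{-\delta m/4}\binom nm$ of them.

Sum over $U$ and use (11). Since $\eta$ is small, the containers without a long arc contribute $e^{-\Omega(m)}\binom nm$ arcs. As $m\le2q$, this proves (a).

### Proof of (b)

Apply Lemma 7 to $\mathbb P$ with $R=n$ and $\eta=q^{-1/3+1/(6k)}$. The resulting family satisfies $\log|\mathcal U|=o(q^{2/3})$. Proposition 11 deals with the members that contain a long arc. By (10), the members of size at most $(1-\varepsilon/2)n$ contribute $e^{-\Omega(m)}\binom nm$ arcs.

In any other member $U$, take a maximal family of disjoint dependent $k$-sets. Deleting these sets leaves no dependent $k$-set. Since $U$ contains no long arc, the family has at least $\varepsilon n/(2k)$ members. By (P1) and (11), the number of arcs of size $m$ in $U$ is at most
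$$2\exp\Bigl(-\Omega\bigl(m(m/n)^{k-1}\bigr)+O(m\eta\log q)\Bigr)\binom nm .$$
Now $(m/n)^{k-1}=\Omega(q^{-1/3+1/(3k)})$, which dominates $\eta\log q$. Also $m(m/n)^{k-1}=\Omega(q^{2/3})$. So these containers contribute $e^{-\Omega(q^{2/3})}\binom nm$ arcs in all. This proves (b).

### The asymptotic formulas

For $m\ge k+2$, exactly $\nu_k(q)\binom nm$ arcs of size $m$ lie on normal rational curves. Together with (a) and (b), this gives the formula for arcs of size $m$.

By Lemma 9(iii), no arc has more than $n$ points. There are only $2^{o(q)}$ subsets of $\mathbb P$ of size less than $q^{1-1/(3k)}$. Summing over the remaining sizes and using (b) gives the total $(\nu_k(q)+o(1))2^{q+1}$. ∎
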